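\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\hV}{\widehat V}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\OB}{OB}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\supp}{supp}

\title{Right-veering monodromy and contact homology in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

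\begin{document}

\begin{abstract}
We define a contact class in the fixed point Floer homology of the monodromy of an open book of any dimension, and call the monodromy right-veering if this class is non-zero. We prove that every open book supporting a contact manifold with non-zero contact homology is right-veering. Consequently, a product of negative Dehn twists along arbitrary exact Lagrangian spheres in an arbitrary Liouville page gives an algebraically overtwisted manifold. This removes a homological hypothesis from a theorem of Zhou, as he expected to be possible. We also show that if a monodromy and its inverse both give non-zero contact homology, then the monodromy does not change the rank of fixed point or Lagrangian Floer homology. The proofs use only transversely cut out moduli spaces, together with Pardon's construction of contact homology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
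\tableofcontents

\section{Introduction}

By work of Giroux and Mohsen \cite{Gir}, every closed contact manifold is supported by an open book $\OB(V,\phi)$, where the page $V$ is a Liouville domain and the monodromy $\phi$ is a compactly supported exact symplectomorphism. A basic problem is to read the properties of the contact structure from $\phi$. In dimension three, Honda--Kazez--Mati\'c \cite{HKM} proved that a contact structure is tight if and only if all of its supporting open books are \emph{right-veering}, meaning that no arc is sent to the left.

In higher dimensions the main test for tightness is contact homology $\CH$, which we take with $\Q$ coefficients as constructed by Pardon \cite{Par}. It vanishes for overtwisted manifolds \cite{Yau,BvK,CMP}, and a manifold with $\CH=0$ is called \emph{algebraically overtwisted} \cite{BN}. Such a manifold satisfies the Weinstein conjecture and has no strong filling; see \cite{Par,MZ}.

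Vanishing has been established for several special kinds of monodromy. Bourgeois--van Koert \cite{BvK} treated negative stabilizations, and Chiang--Ding--van Koert \cite{CDvK} treated certain left-handed fibered twists. Zhou \cite[Corollary 1.2]{Zho} proved that $\OB(V,\tau_L^{-1})$ is algebraically overtwisted when $\tau_L$ is the Dehn twist along a Lagrangian sphere with $[L]\neq0$ in $H_*(V;\Q)$. He expected the hypothesis on $[L]$ to be redundant, on the basis of the regular Lagrangian conjecture. For general monodromies of Weinstein pages, Colin--Honda--Tian \cite{CHT} defined a contact class in higher-dimensional Heegaard Floer homology, whose vanishing obstructs Liouville fillings and implies the Weinstein conjecture.

We prove a vanishing criterion for contact homology that applies to every page and every monodromy. Let $HF_*(\phi)$ be fixed point Floer homology over $\Q$, with the perturbation at the boundary for which $HF_*(\mathrm{id})\cong H_*(V;\Q)$. Since $\phi$ is the identity near the boundary, a point close to a component $K$ of $\partial V$ determines a cycle. We call its homology class the \emph{contact class} at $K$, and we say that $\phi$ is \emph{right-veering} if the contact class at every $K$ is non-zero (Definition~\ref{def:rv}). For surfaces, Baldwin--Ni--Sivek \cite{BNS} showed that fixed point Floer homology detects the classical right-veering property; see also Remark~\ref{rmk:surface}.

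\begin{theorem}\label{thm:main}
Let $V$ be a connected Liouville domain of dimension $2n\ge2$ and let $\phi$ be a monodromy of $V$. If $\CH(\OB(V,\phi))\neq0$, then $\phi$ is right-veering.
\end{theorem}

There is no assumption on Chern classes or on the Reeb dynamics of the binding, and $V$ need not be Weinstein.

\subsection{Consequences of Theorem \ref{thm:main}}

The first consequence confirms Zhou's expectation, without any appeal to the regular Lagrangian conjecture. Exactness of a Lagrangian sphere is automatic for $n\ge2$.

\begin{corollary}\label{cor:twist}
Let $L_1,\dots,L_k$, $k\ge1$, be exact Lagrangian spheres in a connected Liouville domain $V$. Then
\[
\OB(V,\tau_{L_1}^{-1}\cdots\tau_{L_k}^{-1})
\]
is algebraically overtwisted. So is $\OB(V,\tau_{L_1}^{-1}\psi)$, for any monodromy $\psi$ of a Liouville subdomain disjoint from $L_1$.
\end{corollary}

The second is a version of the Honda--Kazez--Mati\'c theorem in every dimension.

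\begin{corollary}\label{cor:HKM}
For a closed connected contact manifold $Y$, each of the following conditions implies the next.
\begin{enumerate}
\item $\CH(Y)\neq0$.
\item Every open book supporting $Y$ is right-veering.
\item $Y$ is tight.
\end{enumerate}
\end{corollary}

We do not claim either converse. In particular, we do not claim that the manifolds of Corollary~\ref{cor:twist} are overtwisted.

As with arcs on a surface, a single Lagrangian can show that $\phi$ fails to be right-veering.

\begin{corollary}\label{cor:lag}
Let $L\subset V$ be an exact spin Lagrangian which is cylindrical near its non-empty Legendrian boundary. Suppose that $HF_*(\phi(L),L;\Q)=0$, where the boundary of $\phi(L)$ is pushed slightly in the negative Reeb direction. Then $\OB(V,\phi)$ is algebraically overtwisted.
\end{corollary}

A mapping class of a surface is trivial if both it and its inverse are right-veering. Our last result is the Floer-theoretic form of this fact.

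\begin{corollary}\label{cor:anti}
Suppose that $\OB(V,\phi)$ and $\OB(V,\phi^{-1})$ both have non-zero contact homology. Then
\[
\dim HF_*(\phi^k)=\dim H_*(V;\Q),\qquad \dim HF^*(\phi(L_0),L_1)=\dim HF^*(L_0,L_1)
\]
for all $k\in\Z$ and all closed exact spin Lagrangians $L_0,L_1\subset V$.
\end{corollary}

\subsection{Ingredients of the proof}

Suppose that $\OB(V,\phi)$ bounds a Lefschetz fibration. Following Seidel \cite{Sei08}, its holomorphic sections define a cocycle on the Floer complex of $\phi$. A constant section near the boundary of the fiber shows that this cocycle is non-zero on the contact class. We make the same count in a cobordism whose concave end is $\OB(V,\phi)$ and whose convex end is the mapping torus. The result is a chain map from the Floer complex to the contact homology algebra which takes the contact class to $\pm1$.

The technique of running an argument about fillings in a cobordism, so that contact homology accounts for the concave end, is used by Zhou \cite{Zho} and by Avdek--Li--Zhou \cite{ALZ}; the latter combine it with a gap in the action spectrum. Our gap, constructed in \S\ref{s2}, leaves room for at most one negative puncture, so no multiple covers occur. We review the homology theories in \S\ref{s3}. The contact class is defined in \S\ref{s4}, where its properties are all derived from one variant of the integrated maximum principle of \cite[Lemma 7.2]{AS} and \cite[Lemma 2.2]{CO}. The main results are proved in \S\ref{s5}.

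\section{Open books and their Reeb dynamics}\label{s2}

This section fixes conventions and realizes an open book as a hypersurface all of whose closed Reeb orbits are long.

\subsection{Monodromies and walls}

Let $(V,\lambda)$ be a connected Liouville domain, with $\omega=d\lambda$, Liouville vector field $Z$, and completion $\hV=V\cup([1,\infty)_r\times\partial V)$. Hamiltonian vector fields satisfy $\iota_{X_g}\omega=-dg$, so $X_r$ is the Reeb vector field of $\partial V$. Fix $P>0$ smaller than the period of every closed Reeb orbit of $\partial V$.

A \emph{monodromy} is a diffeomorphism $\phi$ with $\phi^*\lambda-\lambda=dF$, where $\phi$ and $F$ have compact support in the interior of $V$. Every compactly supported symplectomorphism is isotopic to one \cite[\S7.3]{Gei}. Its mapping torus is
\[
M=([0,1]_\theta\times\hV)/\bigl((1,y)\sim(0,\phi(y))\bigr),\qquad \lambda_M=\lambda+d(\chi(\theta)F),
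\]
where $\chi=0$ near $0$ and $\chi=1$ near $1$. Put
\[
m=\max|\chi'F|\ \ge\ \max|F|.
\]

\begin{definition}
A \emph{wall} is the boundary $\Sigma$ of a compact, possibly disconnected, codimension zero submanifold $V_\Sigma\subset\hV$ such that $\supp\phi$ lies in the interior of $V_\Sigma$ and $Z$ points outward along $\Sigma$. Points of $\hV\setminus V_\Sigma$ are \emph{outside} $\Sigma$. We write $r_\Sigma$ for the function near $\Sigma$ with $r_\Sigma|_\Sigma=1$ and $Zr_\Sigma=r_\Sigma$.
\end{definition}

Every component of $\hV\setminus V_\Sigma$ is unbounded, since Stokes' theorem would give a bounded component negative volume. Hence $F=0$ outside $\Sigma$. There $M$ is a product and $\lambda_M=\lambda$.

\subsection{A contact form with long orbits}

Write points of $\C$ as $\sqrt{\rho/\pi}\,e^{2\pi i\theta}$, so that $\rho\,d\theta$ is the standard Liouville form. Define
\[
E=\bigl((0,\infty)_\rho\times M\bigr)\cup\bigl(\C\times(\hV\setminus V)\bigr),\qquad \Theta=\lambda_M+\rho\,d\theta .
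\]
Then $d\Theta$ is symplectic, and there is a projection $\mathrm{pr}:E\to\C$.

Given $T>m+1$, choose a convex nondecreasing function $h(r)$ that vanishes for $r\le2$ and tends to infinity, slowly enough that the solution $r_0$ of $h(r_0)=T$ satisfies $r_0P\ge T$. Extend $h$ by zero over $V$, and set $H=\rho+h$ on $E$.

\begin{proposition}\label{prop:form}
There is a closed hypersurface $Y\subset\{H<T+1\}$ with the following properties.
\begin{enumerate}
\item The form $\alpha=\Theta|_Y$ is a nondegenerate contact form for $\OB(V,\phi)$.
\item $Y$ is the concave boundary of a closed region $X\subset E$ that contains $\{H\ge T+1\}$, and $X\cap\{H\le T+1\}$ is compact.
\item Every closed Reeb orbit of $\alpha$ has period greater than $T-m-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider first the compact set $Y_0=\{H=T\}$. We have $X_H=\partial_\theta+h'X_r$. Convexity gives $h\le rh'$, so on $Y_0$
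\[
\Theta(X_H)=T+\chi'F+(rh'-h)\ge T-m>0 .
\]
Thus the Liouville vector field of $\Theta$ is transverse to $Y_0$ and points into $\{H\ge T\}$, and the Reeb vector field of $Y_0$ is a positive multiple of $X_H$.

The function $\theta$ defines an open book on $Y_0$. Its pages are $(\{h<T\},\omega)$, its binding is $\{\rho=0,\ r=r_0\}$, and its monodromy is $\phi$. This is Giroux's contact manifold $\OB(V,\phi)$.

A closed orbit of $X_H$ off the binding has positive integer period, because $d\theta(X_H)=1$. Its action is therefore at least $T-m$. A closed orbit in the binding has action at least $r_0P\ge T$. The minimal period is lower semicontinuous in the contact form, so a $C^\infty$-small generic perturbation $Y$ of $Y_0$ has all three properties.
\end{proof}

\section{Fixed point Floer homology and contact homology}\label{s3}

We recall the standard results that we use. All coefficients are rational, and all counts are signed by means of the usual orientation lines.

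\subsection{Fixed point Floer homology}\label{ss:HF}

A \emph{Floer datum} consists of a function $g$ on $M$ and a fiberwise $\omega$-compatible almost complex structure $J$, such that for large $r$
\[
g=-\kappa r\quad(0<\kappa<P),\qquad \lambda\circ J=dr .
\]
An \emph{orbit} is a section $x:S^1\to M$ tangent to $\partial_\theta+X_g$. Its action is
\[
\cA(x)=\int x^*(\lambda_M-g\,d\theta).
\]
We always assume that the orbits are nondegenerate and that $J$ is regular. The complex $CF_*(\phi)$ is generated by the orbits. Its differential counts sections $v$ of $\R\times M\to\R\times S^1$ solving
\[
\partial_sv+J(\partial_\theta v-X_g)=0,
\]
with input at $s=+\infty$ and output at $s=-\infty$. Its homology $HF_*(\phi)$ does not depend on the datum. More precisely, if $g\le g'$, the continuation map from $g$ to $g'$ is a quasi-isomorphism \cite{Ulj17}.

More generally, let $B$ be a genus zero Riemann surface with one positive puncture and some negative punctures, carrying a flat $\hV$-bundle whose holonomies are monodromies. Let $G=g_b\beta$, where $\beta$ is a one-form on $B$ and $g_b$ is a Hamiltonian on the fiber over $b\in B$. Given fiberwise almost complex structures, we consider sections satisfying
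\begin{equation}\label{eq:floer}
(dv-X_G)^{0,1}=0,
\end{equation}
where the data agree with Floer data on the ends and have the above linear form for large $r$. Outside a wall the bundle is trivial, and the one-form $\eta=v^*\lambda-G(v)$ satisfies
\begin{equation}\label{eq:energy}
d\eta=\tfrac12|dv-X_G|^2\,\mathrm{vol}-(d_BG)(v).
\end{equation}
Here $d_B$ is the exterior derivative along $B$ at a fixed point of the fiber. On a cylinder, \eqref{eq:energy} holds on all of $M$ with $\lambda_M$ in place of $\lambda$. We call $G$ \emph{monotone} where $d_BG\le0$. For $G=g_s\,d\theta$ this means $\partial_sg_s\le0$. A solution with $dv=X_G$ is called \emph{horizontal}.

Let $HF^*(\phi)$ be the dual of $HF_*(\phi)$. Taking $B$ to be a pair of pants gives associative products
\[
HF^*(\phi)\otimes HF^*(\psi)\to HF^*(\phi\psi).
\]
The ring $HF^*(\mathrm{id})$ is $H^*(V;\Q)$, and its unit acts as the identity. Likewise these groups act, unitally and associatively, on the Floer cohomology of closed exact spin Lagrangians, with a class in $HF^*(\phi)$ moving one Lagrangian by $\phi$. See \cite{Sei08,Sei15,Sei17,Rit}. These products are needed only for Corollary~\ref{cor:anti}.

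\subsection{Contact homology}

Let $\alpha$ be a nondegenerate contact form on a closed manifold $Y$, and let $J$ be a cylindrical almost complex structure on $\R\times Y$. Let $\CC(Y)$ be the free graded-commutative unital $\Q$-algebra with a generator $q_\gamma$ for each good Reeb orbit. We use the following results of Pardon \cite{Par}.
\begin{enumerate}
\item $\CC(Y)$ has a differential given by virtual counts of genus zero curves with one positive puncture, and its homology $\CH(Y)$ is a contact invariant.
\item The virtual count is zero if the compactified moduli space is empty. It is the geometric count if that space is a finite set of regular curves.
\item A Liouville cobordism with concave end $Y_-$ and convex end $Y_+$ induces a unital map $\CH(Y_+)\to\CH(Y_-)$.
\end{enumerate}
Note that $\CH(Y)=0$ exactly when $1$ is a boundary.

\begin{lemma}\label{lem:linear}
Suppose that all Reeb periods exceed $\ell$, and let $J$ be generic. Let $\gamma$ have period less than $2\ell$. Then $\gamma$ is simple, and every nontrivial genus zero curve whose only positive puncture is at $\gamma$ is a regular plane or cylinder of index at least one. Moreover
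\[
\partial q_\gamma=n_\gamma+\sum_{\gamma'}n_{\gamma,\gamma'}\,q_{\gamma'},
\]
where $n_\gamma$ and $n_{\gamma,\gamma'}$ are the geometric counts of index one planes and cylinders modulo translation.
\end{lemma}

\begin{proof}
The bound on the period shows that $\gamma$ is simple and, by Stokes' theorem, that there is at most one negative puncture. The curves are therefore somewhere injective, and so regular for generic $J$ \cite{Dra,Wen}. Translation invariance gives index at least one. Hence an index one curve cannot break, and the formula follows from (2).
\end{proof}

\section{The contact class of a monodromy}\label{s4}

We now define the contact class and study its behavior under inclusions of pages, products and open-closed maps.

\subsection{An action inequality}

We say that $(g,J)$ is \emph{adapted} to a wall $\Sigma$ if, at the points of $\Sigma$, the function $g$ agrees to first order with a constant multiple of $r_\Sigma$, and $\lambda\circ J=dr_\Sigma$. The constant may depend on the point of the base. Then $X_g$ is tangent to $\Sigma$. We only use adapted Floer data with no orbits in $\Sigma$.

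In the next lemma, $u$ is a finite energy solution of \eqref{eq:floer} with connected domain $(S,j)$. The proof only involves the open set $S_{\mathrm{out}}\subset S$ on which $u$ is outside $\Sigma$. It therefore applies equally to any curve which has the form $(w,v)$ outside and near $\Sigma$, where $w$ is a holomorphic map to $B$ and $v$ solves the pullback of \eqref{eq:floer}. We will use this in \S\ref{s5}.

\begin{lemma}\label{lem:wall}
Suppose that the data are adapted to $\Sigma$ and monotone outside $\Sigma$. Let $x$ be the positive orbit of $u$, and let $y_1,\dots,y_k$ be those negative orbits that lie outside $\Sigma$. Put $a=\cA(x)$ if $x$ is outside $\Sigma$, and $a=0$ otherwise. Then
\[
a\ge\sum_i\cA(y_i).
\]
If equality holds, then either $S_{\mathrm{out}}$ is empty, or $S_{\mathrm{out}}=S$ and $u$ is horizontal.
\end{lemma}

\begin{proof}
Put $f=r_\Sigma\circ v-1$ where $v$ is near $\Sigma$. This is a relatively compact part of $S$. Along $\Sigma$ we have $g=\lambda(X_g)$, $dr_\Sigma(X_g)=0$ and $\lambda=-dr_\Sigma\circ J$. So at points where $f=0$, equation \eqref{eq:floer} gives
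\begin{equation}\label{eq:dc}
\eta=\lambda\circ(dv-X_G)=-dr_\Sigma\circ(dv-X_G)\circ j=-df\circ j .
\end{equation}
At nearby points, $\eta+df\circ j=O(|f|)$.

For a small regular value $\varepsilon>0$ of $f$, let $S_\varepsilon=S_{\mathrm{out}}\setminus\{0<f<\varepsilon\}$. If $t$ is a positively oriented tangent vector to $\partial S_\varepsilon$, then $jt$ points inward, so $df(jt)\ge0$. Therefore
\[
\int_{\partial S_\varepsilon}\eta\le C\varepsilon\cdot\operatorname{length}(f^{-1}(\varepsilon)).
\]
By the coarea formula the length is an integrable function of $\varepsilon$, so the right side tends to zero along some sequence $\varepsilon\to0$. Stokes' theorem and \eqref{eq:energy} now give
\[
a-\sum_i\cA(y_i)\ \ge\ \int_{S_{\mathrm{out}}}d\eta\ \ge\ \frac12\int_{S_{\mathrm{out}}}|dv-X_G|^2 .
\]

In the case of equality, $v$ is horizontal on $S_{\mathrm{out}}$. Along any path in $S_{\mathrm{out}}$ it then follows a vector field tangent to $\Sigma$, and so cannot reach $\Sigma$. As $S$ is connected, $S_{\mathrm{out}}$ is empty or all of $S$.
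\end{proof}

In particular, all solutions stay inside the wall $\{r=r_\infty\}$ when $r_\infty$ is large.

\subsection{Pointed Floer data}

\begin{definition}
Let $p$ be a point outside a wall $\Sigma$. A Floer datum $(g,J)$ is \emph{pointed} at $(\Sigma,p)$ if the following hold.
\begin{itemize}
\item[(P1)] It is adapted to $\Sigma$.
\item[(P2)] The function $g$ vanishes on $S^1\times\{p\}$ and is negative elsewhere. Near $p$ it is independent of $\theta$, its Hessian at $p$ is negative definite, and the linearized flow at $p$ has no nonconstant orbit of period at most one.
\item[(P3)] Every orbit outside $\Sigma$, other than the constant orbit $p$, has positive action.
\end{itemize}
It \emph{belongs to} a component $K$ of $\partial V$ if $p$ can be joined outside $\Sigma$ to the end of $\hV$ over $K$.
\end{definition}

Note that $\cA(p)=0$, and that every pointed datum belongs to at least one $K$.

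\begin{lemma}\label{lem:data}
Let $\Sigma_1,\dots,\Sigma_k$ be pairwise disjoint walls, and let $p$ be a point which is outside $\Sigma_1$ and lies on none of them. Let finitely many Floer data be given whose Hamiltonians $g_i$ satisfy {\rm(P2)}. For every sufficiently small $\delta>0$ there is a Floer datum $(g,J)$ satisfying {\rm(P2)} such that:
\begin{enumerate}
\item $g=-\delta r_{\Sigma_j}$ and $\lambda\circ J=dr_{\Sigma_j}$ near each $\Sigma_j$;
\item every orbit other than $p$ that is outside some $\Sigma_j$ has positive action;
\item $g\ge g_i/2$ for every $i$;
\item every orbit has action at most $m+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose neighborhoods $U\Subset U'$ of $\supp\phi$ whose closures lie in the interior of every $V_{\Sigma_j}$. Choose a function $g_*\le0$ on $\hV$ which equals $-1$ on $U$, equals $-r_{\Sigma_j}$ near $\Sigma_j$, and equals $-r$ at infinity. We also require that it be Morse off $U'$ and vanish only at $p$. It is $\phi$-invariant, so it is a function on $M$.

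For small $\delta$, the orbits of $\delta g_*$ are the constant sections at those critical points $y$ of $g_*$ that are fixed by $\phi$. They have action $F(y)-\delta g_*(y)\le m+\frac12$, and $F(y)=0$ if $y$ is outside a wall. Also $\delta g_*\ge g_i/4$ for small $\delta$, since both functions are negative off $p$, nondegenerate at $p$ and linear at infinity.

Let $g$ be a sufficiently small nondegenerate perturbation of $\delta g_*$ supported in $U'$. Regularity is achieved by varying $J$ near the orbits \cite{FHS}, hence away from the walls.
\end{proof}

We say that data for \eqref{eq:floer} on $B$ are \emph{pointed} at $(\Sigma,p)$ if they are adapted to $\Sigma$, monotone outside $\Sigma$, pointed on every end, and $G$ vanishes at $p$ together with its fiberwise derivative.

\begin{lemma}\label{lem:const}
For pointed data, the only solution with positive orbit $p$ is the constant one. It is regular of index zero.
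\end{lemma}

\begin{proof}
In Lemma~\ref{lem:wall} we have $a=0$, while $\cA(y_i)\ge0$ by (P3). So equality holds. Since $S_{\mathrm{out}}\neq\emptyset$, the solution is horizontal. It is then independent of $s$ on the positive end, so it equals $p$ there, and hence everywhere.

Let $Q$ be the quadratic part of $G$ at $p$. Then $d_BQ\le0$. The linearized equation is \eqref{eq:floer} for $Q$, on maps $\zeta:B\to T_p\hV$. For a decaying solution, integrating \eqref{eq:energy} with a linear primitive of $\omega_p$ shows that $\zeta$ is horizontal. So $\zeta$ vanishes on the positive end, and hence everywhere. Thus the linearized operator is injective.

By (P2), the Hessians on the ends can be scaled towards zero without losing nondegeneracy. The index is therefore that of $\bar\partial$ on $\C^n$-valued functions with small exponential weights. The Hessians are negative definite, so the weights force vanishing at the positive puncture and allow arbitrary limits at the negative ones. This is the index of $\mathcal O(-1)^{\oplus n}$ on the sphere, which is zero.
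\end{proof}

\begin{remark}[Transversality]\label{rmk:trans}
In each domain-dependent problem below there is a disk $D\subset B$ over which $\beta\ne0$ and, outside $\Sigma$, the form $d_BG$ is negative except for a nondegenerate zero at $p$. We perturb $g_b$ over $D$ by small functions which vanish to third order at $p$ and along the walls in use, and which vanish for $r\ge r_\infty$. This preserves adaptedness and pointedness.

No solution maps an open subset of $D$ into a wall, because \eqref{eq:dc} would give $d\eta=0$ there, contradicting \eqref{eq:energy}. A solution equal to $p$ on an open set is constant, by unique continuation. Every other solution passes through the region where the perturbation is unconstrained. The usual Sard--Smale argument and Lemma~\ref{lem:const} thus make all solutions regular. We always make such a choice.
\end{remark}

By Lemma~\ref{lem:const}, the orbit $p$ is a cycle in $CF_*(\phi)$ for every pointed datum. We call $[p]$ the \emph{contact class}.

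\begin{proposition}\label{prop:indep}
If $[p]=0$ for one pointed datum belonging to $K$, then $[p]=0$ for all of them.
\end{proposition}

\begin{proof}
We use two moves. First, suppose that $g$ and $g'$ are pointed at the same $(\Sigma,p)$ and that $g'\ge g/2$. The linear homotopy with $g$ at the positive end and $g'$ at the negative end is pointed. By Lemma~\ref{lem:const}, the continuation quasi-isomorphism sends $p$ to $\pm p$.

Second, let $f$ be a Hamiltonian diffeomorphism compactly supported outside $\Sigma$. It commutes with $\phi$ and preserves the actions of closed orbits. So it carries a datum pointed at $(\Sigma,p)$ to one pointed at $(\Sigma,f(p))$, and it induces an isomorphism of complexes sending $p$ to $\pm f(p)$.

Now take two pointed data belonging to $K$, with walls $\Sigma_1$ and $\Sigma_2$. Choose $R$ so large that $\Sigma_R=\{r=R\}$ is outside both. By the second move we may assume that both data have the same point $p$, lying in the end over $K$ and outside $\Sigma_R$. By Lemma~\ref{lem:data} and the first move, we may replace the $i$th datum by one that is pointed at both $(\Sigma_i,p)$ and $(\Sigma_R,p)$. One more application, with the wall $\Sigma_R$, relates both to a common datum.
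\end{proof}

\begin{definition}\label{def:rv}
The monodromy $\phi$ is \emph{right-veering at $K$} if $[p]\neq0$ for the pointed data belonging to $K$. It is \emph{right-veering} if this holds at every component $K$ of $\partial V$.
\end{definition}

\subsection{Subdomains and Dehn twists}

The next result says that the contact class is respected by the Viterbo transfer map for symplectomorphisms; compare \cite{Ulj19}.

\begin{proposition}\label{prop:local}
Let $V_0,V_1$ be disjoint Liouville subdomains in the interior of $V$, with $V_0$ connected and $V_1$ possibly empty. Let $\phi=\phi_0\phi_1$, where $\phi_i$ is a monodromy of $V_i$ extended by the identity. If $\phi_0$ is not right-veering in $V_0$, then $\phi$ is not right-veering in $V$.
\end{proposition}

\begin{proof}
Enlarge $V_0$ and $V_1$ slightly along the Liouville flow, to disjoint domains $V_0^+$ and $V_1^+$. This gives walls $\Sigma=\partial V_0\cup\partial V_1$ and $\Sigma^+=\partial V_0^+\cup\partial V_1^+$. Choose $p$ in the interior of $V_0^+\setminus V_0$, over a component of $\partial V_0$ at which $\phi_0$ is not right-veering. Apply Lemma~\ref{lem:data} to $\Sigma$, $\Sigma^+$ and $p$. The resulting datum is pointed at $(\Sigma,p)$.

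Restrict it to $V_0^+$ and extend it linearly over $\hV_0$. For small $\delta$ this is a datum for $\phi_0$ pointed at $(\partial V_0,p)$, with no orbits outside $V_0^+$.

Consider a Floer cylinder for $\phi$ whose positive orbit lies in $V_0^+$, and apply Lemma~\ref{lem:wall} to $\Sigma^+$. Here $a=0$, and all orbits outside $\Sigma^+$ have positive action. So the negative orbit is inside $\Sigma^+$, equality holds, and the cylinder never goes outside $\Sigma^+$. Being connected, it lies in $V_0^+$. The same holds for the cylinders in $\hV_0$.

Hence $CF_*(\phi_0)$ is a subcomplex of $CF_*(\phi)$. As $p$ is a boundary in the former, it is a boundary in the latter.
\end{proof}

\begin{lemma}\label{lem:twist}
The negative Dehn twist $\tau^{-1}$ of $D^*S^n$ satisfies $HF_*(\tau^{-1})=0$. In particular, it is not right-veering.
\end{lemma}

\begin{proof}
Let $r$ be the norm on $T^*S^n$ for the round metric, and let $\sigma_t$ be the flow of $X_r$ off the zero section. All its orbits have minimal period $2\pi$. Choose a nonincreasing function $\nu(r)$ which equals $\pi$ near $0$ and vanishes for $r\ge\frac12$. The Dehn twist $\tau$ is $\sigma_{\nu(r)}$, extended by the antipodal map on the zero section.

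Take a function $g(r)$ with $-\pi<g'<0$ for $r>0$, which is a multiple of $r^2$ near $0$ and a multiple of $r$ at infinity. It is $\tau$-invariant. Its orbits are the fixed points of the map which is antipodal on the zero section and equals $\sigma_{g'(r)-\nu(r)}$ elsewhere. Since $-2\pi<g'-\nu<0$, there are none.
\end{proof}

\subsection{Products and Lagrangians}\label{ss:ops}

In this subsection the wall is $\Sigma=\{r=2\}$. Outside it, all Hamiltonians are small multiples of one function $g_*$, as in the proof of Lemma~\ref{lem:data}. For $a\in HF^*(\phi)$, write $a(p)$ for the value of $a$ on the contact class. By the first move in Proposition~\ref{prop:indep}, continuation maps preserve $a(p)$ up to sign.

\begin{proposition}\label{prop:mult}
For $a\in HF^*(\phi)$ and $b\in HF^*(\psi)$ we have $(ab)(p)=\pm a(p)\,b(p)$. In particular, a product of right-veering monodromies is right-veering.
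\end{proposition}

\begin{proof}
On the pair of pants, choose $\beta$ with $d\beta\ge0$ which equals $3\delta\,d\theta$ on the positive end and $\delta\,d\theta$ on both negative ends. Take $G=g_*\beta$ outside $\Sigma$, with adapted almost complex structures. Then $d_BG=g_*\,d\beta\le0$, so the data are pointed. By Lemma~\ref{lem:const}, the chain map $CF_*(\phi\psi)\to CF_*(\phi)\otimes CF_*(\psi)$ dual to the product sends $p$ to $\pm p\otimes p$.
\end{proof}

Let $L$ be an exact spin Lagrangian which is cylindrical near $\partial L\ne\emptyset$. Place its completion $\widehat L$ in the fiber $\theta=0$ of $M$. The complex $CF_*(\phi(L),L)$ is generated by the integral curves of $\partial_\theta+X_g$ that go once around $M$, from $\widehat L$ to $\widehat L$. At infinity $X_g$ is a negative multiple of the Reeb vector field, so this complex computes the group in Corollary~\ref{cor:lag}. Choose $p\in\widehat L$ outside $\Sigma$, and choose $g_*$ so that $g_*|_{\widehat L}$ is also Morse outside $\Sigma$.

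\begin{proposition}\label{prop:oc}
For small $\delta$, the constant path $p$ is a cycle in $CF_*(\phi(L),L)$. If it is a boundary, then $\phi$ is not right-veering.
\end{proposition}

\begin{proof}
For small $\delta$, the generators outside $\Sigma$ correspond to the critical points $y$ of $g_*|_{\widehat L}$. Since $Z$ is tangent to $\widehat L$, we have $\lambda(X_{g_*})=dg_*(Z)=0$ at $y$. So the integral of $\lambda-g\,d\theta$ over the corresponding generator is $-\delta g_*(y)+o(\delta)$. It is positive for $y\neq p$, and it is zero for the constant path $p$.

Outside $\Sigma$, the form $\eta$ vanishes along any boundary arc which is mapped to $\widehat L$ and along which $\beta=0$. The proofs of Lemmas~\ref{lem:wall} and~\ref{lem:const} therefore apply with such boundary conditions. They show that a solution with positive limit $p$ is constant and has injective linearization. Applied to strips, this gives $\partial p=0$.

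Now let $B$ be a disk with one positive boundary puncture and one negative interior puncture. Take $G=g_*\beta$ outside $\Sigma$, where $d\beta\ge0$, $\beta$ vanishes along $\partial B$, and $\beta$ has weights $2\delta$ and $\delta$ on the positive and negative ends. Counting solutions gives the open-closed chain map $CF_*(\phi(L),L)\to CF_*(\phi)$.

The constant solution has the index of $\bar\partial$ on a disk with boundary values in $\R^n$ and a zero prescribed at one boundary point. This index is $n-n=0$, so the solution is regular. Thus the open-closed map sends $p$ to $\pm p$.
\end{proof}

\begin{remark}\label{rmk:surface}
This explains the terminology. If $V$ is a surface and $L$ is an arc, the summand of $HF_*(\phi(L),L)$ containing $[p]$ is the Floer homology of the two lifts through a lift of $p$ in the universal cover. When $\phi$ sends $L$ to the left at that end, these lifts have unlinked ends and the summand vanishes. We do not use this remark below.
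\end{remark}

\section{Proofs of the main results}\label{s5}

\subsection{Proof of Theorem \ref{thm:main}}

The theorem follows from the next proposition.

\begin{proposition}\label{prop:map}
For every component $K$ of $\partial V$, there are a pointed datum belonging to $K$, a nondegenerate contact form on $Y=\OB(V,\phi)$, and a chain map
\[
\Phi:CF_*(\phi)\to\CC(Y)\qquad\text{with}\qquad\Phi(p)=\pm1 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the cobordism.} Put $T=3m+6$ and $\ell=T-m-1=2m+5$. Let $h$, $Y$ and $X$ be as in Proposition~\ref{prop:form}. Choose $r_1$ with $h(r_1)>T+1$, and let $\Sigma=\{r=r_1\}$. The part of $X$ outside $\Sigma$ is the full product $\C\times\{r>r_1\}$.

Choose $p$ outside $\Sigma$ in the end over $K$. Let $(g,J)$ be a datum pointed at $(\Sigma,p)$, given by Lemma~\ref{lem:data}. In particular $g\le0$, and every orbit has action at most $m+1$.

Let $\hX$ be $X$ with the negative half of the symplectization of $Y$ attached. Choose a function $\sigma(\rho)$ which is $0$ for $\rho\le T+2$, is $1$ for $\rho\ge T+3$, and has positive derivative in between. Put
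\[
G=\sigma(\rho)\,g\,d\theta .
\]
This is monotone everywhere. The form $d(\Theta-G)$ is symplectic: its horizontal spaces are spanned by $\partial_\rho$ and $\partial_\theta+\sigma X_g$, and its value on this pair is $1-\sigma'g>0$.

Choose a $d(\Theta-G)$-compatible almost complex structure on $\hX$ as follows.
\begin{itemize}
\item On the negative end it is cylindrical, and generic as in Lemma~\ref{lem:linear}.
\item On $\{H\ge T+1\}$ it preserves the horizontal and vertical spaces and makes $\mathrm{pr}$ holomorphic. Its vertical part is adapted to $\Sigma$, satisfies $\lambda\circ J=dr$ for large $r$, and is the given $J$ for $\rho\ge T+3$.
\end{itemize}
Holomorphic curves in $\{H\ge T+1\}$ then have the form $(w,v)$, where $w$ is a holomorphic map to $B=\C$ and $v$ solves the pullback of \eqref{eq:floer}.

\smallskip
\emph{Step 2: the curves.} Consider connected finite energy genus zero curves $u$ in $\hX$ with exactly one positive puncture, asymptotic to an orbit $x$ of $g$, and with negative punctures at Reeb orbits $\gamma_1,\dots,\gamma_k$ of $Y$.

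Over $\{\rho>T+1\}$, the map $\mathrm{pr}\circ u$ is proper and holomorphic of degree one. So $u$ is a section there, and for $\rho\ge T+3$ it solves Floer's equation. By Lemma~\ref{lem:wall}, $u$ avoids $\{r>r_\infty\}$ for a fixed large $r_\infty$.

Let $c$ be the loop of $u$ over the circle $\rho=T+2$. Integrating \eqref{eq:energy} over $\rho\ge T+2$ gives $\int_c\lambda_M\le\cA(x)$. Stokes' theorem on the rest of the curve then gives
\begin{equation}\label{eq:gap}
\sum_i\int_{\gamma_i}\alpha\ \le\ \int_c\Theta\ \le\ T+2+\cA(x)\ \le\ 4m+9\ <\ 2\ell .
\end{equation}
All Reeb periods exceed $\ell$. Hence $k\le1$, and if $k=1$ the negative orbit is simple. Write $\cM(x)$ and $\cM(x,\gamma)$ for the resulting moduli spaces of planes and cylinders.

\smallskip
\emph{Step 3: curves asymptotic to $p$, and regularity.} If $x=p$, equality holds in Lemma~\ref{lem:wall}, where Reeb orbits of $Y$ count as lying inside $\Sigma$. So $u$ lies entirely outside $\Sigma$ and is horizontal. It is therefore the section $\C\times\{p\}$. Its normal operator is the one in Lemma~\ref{lem:const}, so it is regular of index zero. Thus
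\begin{equation}\label{eq:p}
\cM(p)=\{\C\times\{p\}\},\qquad \cM(p,\gamma)=\emptyset .
\end{equation}

Now perturb $G$ over a disk in $\{T+2<\rho<T+3\}$, as in Remark~\ref{rmk:trans}. A small perturbation keeps $G$ monotone everywhere, so \eqref{eq:gap} and \eqref{eq:p} persist. Every curve is a section over this disk. For every curve other than $\C\times\{p\}$, the perturbations therefore span the normal directions along a non-empty open set. By unique continuation and the Sard--Smale theorem, all the moduli spaces are regular for a generic choice.

\smallskip
\emph{Step 4: compactness.} The curves have bounded energy and avoid $\{r>r_\infty\}$. We apply Floer compactness over the positive end and SFT compactness \cite{BEHWZ} elsewhere. There is no sphere bubbling, by exactness.

Since the curves are sections over the positive end, the upper levels of a limit building form a chain of Floer cylinders. The level in $\hX$ thus has exactly one positive puncture. By Stokes' theorem, each of its nonconstant components has a positive puncture. So this level is a single curve of the type studied in Step 2. By \eqref{eq:gap} and Lemma~\ref{lem:linear}, each lower level is a single regular plane or cylinder with simple asymptotic orbits.

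Every upper or lower level has index at least one, and the level in $\hX$ has index at least zero. Hence the index zero moduli spaces are finite, and an index one curve can break only into two levels. All levels are regular and all breaking orbits are simple and nondegenerate. So the standard gluing theorem identifies these two-level buildings with the ends of the one-dimensional moduli spaces.

\smallskip
\emph{Step 5: the chain map.} Counting index zero curves, define
\[
\Phi(x)=\#\cM(x)\cdot1+\sum_\gamma\#\cM(x,\gamma)\,q_\gamma .
\]
The ends of the one-dimensional parts of $\cM(x)$ and $\cM(x,\gamma)$ are of two kinds.
\begin{itemize}
\item A Floer cylinder followed by a rigid curve in $\hX$. These give the coefficients of $1$ and $q_\gamma$ in $\Phi(\partial x)$.
\item A rigid cylinder in $\hX$ followed by an index one plane or cylinder in $\R\times Y$. By \eqref{eq:gap} and Lemma~\ref{lem:linear}, these give the corresponding coefficients in $\partial\Phi(x)$, which has no other terms.
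\end{itemize}
Thus $\Phi$ is a chain map, with the usual signs. Finally, \eqref{eq:p} gives $\Phi(p)=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\phi$ is not right-veering at $K$. By Proposition~\ref{prop:indep}, $p$ is a boundary for the datum of Proposition~\ref{prop:map}. Applying $\Phi$ shows that $1$ is a boundary in $\CC(Y)$. Hence $\CH(\OB(V,\phi))=0$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:twist}]
Since $L_1$ is exact, we can add to $\lambda$ an exact form supported near $L_1$ so that a small Weinstein neighborhood $V_0\cong D^*S^n$ becomes a Liouville subdomain. By Gray stability this does not change the contact manifolds. We take $\tau_{L_1}$ to be supported in $V_0$.

By Lemma~\ref{lem:twist} and Proposition~\ref{prop:local}, $\tau_{L_1}^{-1}\psi$ is not right-veering. Theorem~\ref{thm:main} now gives the second statement, and with $\psi=\mathrm{id}$ it gives the case $k=1$ of the first.

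Attaching a Weinstein handle along the Legendrian lift of an exact Lagrangian sphere in a page composes the monodromy with the positive Dehn twist along that sphere \cite{Gir,vK}. So there is a Liouville cobordism with concave end $\OB(V,\tau_{L_1}^{-1}\cdots\tau_{L_k}^{-1})$ and convex end $\OB(V,\tau_{L_1}^{-1})$. The induced map on contact homology is unital and has zero source, so its target is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HKM}]
Theorem~\ref{thm:main} shows that (1) implies (2).

Suppose that $Y$ is overtwisted. By the classification of overtwisted structures \cite{BEM} and the overtwistedness of the sphere $\OB(D^*S^n,\tau^{-1})$ \cite{CMP}, we can write
\[
Y\cong Y'\,\#\,\OB(D^*S^n,\tau^{-1})
\]
for some contact manifold $Y'$. Write $Y'=\OB(V',\phi')$. Then $Y$ is supported by the open book whose page is the boundary connected sum $D^*S^n\,\natural\,V'$ and whose monodromy is $\tau^{-1}\phi'$ \cite{vK}. By Lemma~\ref{lem:twist} and Proposition~\ref{prop:local}, this open book is not right-veering. So (2) implies (3).
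\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lag}]
If $HF_*(\phi(L),L)=0$, then the cycle $p$ of Proposition~\ref{prop:oc} is a boundary. So $\phi$ is not right-veering, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:anti}]
By Theorem~\ref{thm:main} there are classes $a\in HF^*(\phi)$ and $b\in HF^*(\phi^{-1})$ with $a(p)\neq0$ and $b(p)\neq0$. By Proposition~\ref{prop:mult}, every power of $ab$ and of $ba$ is non-zero on the contact class. So $ab$ and $ba$ are not nilpotent in $HF^*(\mathrm{id})=H^*(V;\Q)$. Since $V$ is connected, every element of this ring is nilpotent or invertible. Hence $ab$ and $ba$ are invertible.

By associativity, the two composites of multiplication by $a$ and multiplication by $b$ are isomorphisms. So multiplication by $a$ is an isomorphism $HF^*(\phi^k)\to HF^*(\phi^{k+1})$ for every $k\in\Z$, which gives the first equality. The same argument, applied to the action of $a$ and $b$ on Lagrangian Floer cohomology, gives the second.
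\end{proof}

\end{document}
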